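\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (\textit{#2}).\ }
\numberwithin{equation}{section}

\title{Classification of global solutions to the fractional obstacle problem with quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the global solutions of the obstacle problem for the fractional
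Laplacian $(-\Delta)^\sigma$, in extension form, that grow at most
quadratically. In every dimension and for every $\sigma\in(0,1)$, such a
solution is either a polynomial or has Riesz measure $Q_+^{1-\sigma}dx$, where
$Q$ is a concave polynomial of degree at most two. Each such $Q$ that is
positive somewhere occurs exactly once. Hence a nonempty contact set is an
affine subspace, a half-space, an ellipsoid, a paraboloid, or a cylinder over
an ellipsoid or a paraboloid. The case $\sigma=1/2$ is the thin obstacle
problem. The proof obtains convexity from the maximum principle and then
compares the solution with an explicit one that touches it at a single distant
point. The growth exponent $2$ can be replaced by any exponent below
$2+2\sigma$, and this threshold is sharp.
\end{abstract}

\section{Introduction}

We consider entire solutions of the obstacle problem for the fractional
Laplacian. Let $d\ge1$, $\sigma\in(0,1)$ and $a:=1-2\sigma$. Write
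$X=(x,z)\in\R^d\times\R$ and $L_a:=\nabla\cdot(|z|^a\nabla)$. In the extension
variables of \cite{CS07}, the problem reads
\begin{equation}\label{eq:problem}
\begin{cases}
u(x,z)=u(x,-z),\qquad u(x,0)\ge0,\\[1mm]
L_au\le0 \quad\text{in }\R^{d+1},\\[1mm]
L_au=0 \quad\text{outside }\Lambda_u:=\{(x,0):u(x,0)=0\}.
\end{cases}
\end{equation}
We call $\Lambda_u$ the contact set and $\rho_u:=-L_au$ the Riesz measure of
$u$. For $\sigma=1/2$ this is the thin obstacle, or Signorini, problem. Its
homogeneous solutions appear as blow-ups at a fixed free boundary point
\cite{ACS08,CSS08,GP09}. Solutions that are not homogeneous appear when the
center of the blow-up is allowed to move. They describe the contact set at
intermediate scales near a singular point.

For the classical obstacle problem $\Delta u=\chi_{\{u>0\}}$, the
classification of global solutions has a long history. Bounded contact sets
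with nonempty interior are ellipsoids \cite{Div31,DF86,FS86}, and the planar
case was settled in \cite{Sak81}. Unbounded contact sets in higher dimensions
took much longer. Paraboloids were characterized in dimension at least six in
\cite{ESW23}, and the full classification was obtained in \cite{EFW25}. We
prove the corresponding theorem for \eqref{eq:problem}.

\medskip

{\bf 1. Bounded contact sets: equilibrium measures.-}
Solutions of \eqref{eq:problem} with polynomial growth and compact contact set
were parametrized by their polynomial asymptotics in \cite{ERW21}. For
$\sigma=1/2$ and quadratic growth, it was shown in \cite{EY24} that these
contact sets are ellipsoids and that every ellipsoid occurs. A growth
restriction is needed, since compact contact sets of solutions with faster
growth are very flexible \cite{FY25}.

The compact case is also a problem about interaction energies. If $d>2\sigma$
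and $\Lambda_u$ is compact, then $u(\cdot,0)$ is the sum of a quadratic
polynomial and the Riesz potential of $\rho_u$. Problem \eqref{eq:problem} is
then the Euler--Lagrange system of a quadratically confined Riesz energy, whose
minimizers are Barenblatt profiles on ellipsoids; see \cite{FMMRSV26} and the
references therein.

Our starting point is the proof by Carrillo, Guimar\~aes, Padilla-Garza and Shu
\cite{CGPS26} that such a minimizer is the only bounded continuous steady state
of the associated flow. That proof has two parts. The maximum principle,
applied to second differences, shows that the effective potential of the
minimizer is convex. An unknown state is then compared with the dilations of
the explicit profile, and the dilation is fixed by requiring the two potentials
to agree at one point. Both parts use that potentials of finite measures vanish
at infinity.

\medskip

{\bf 2. Unbounded contact sets: paraboloids.-}
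The works above do not treat unbounded contact sets in \eqref{eq:problem}. To
our knowledge, their classification has remained open for all $d\ge2$, even
when $\sigma=1/2$. Here the mass is infinite and the Riesz potential may
diverge. For $d=2$, the solution attached to a parabola differs from its
quadratic part by a term of order $|X|\log|X|$ if $\sigma=1/2$, and of order
$|X|^{\sigma+1/2}$ if $\sigma>1/2$. Moreover, unlike in the classical problem,
the equation does not prevent the quadratic part from vanishing.

Theorem~\ref{thm:main} gives the classification for all $d$ and $\sigma$. We
follow the two-part scheme of \cite{CGPS26}, with a substitute for decay at
infinity. After proving convexity, we dilate and translate an explicit
paraboloid solution until its value and gradient agree with those of $u$ at one
point, far from both contact sets. The difference $w$ of the two solutions
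grows less than quadratically. A three-ball inequality shows that, at the scale
of the chosen point, $w$ is close to a combination of $d+1$ explicit
homogeneous functions. No nonzero combination has a critical zero at that
point, and so $w\equiv0$.

The plan of comparing with a paraboloid solution that has the same quadratic
part comes from \cite{ESW23,EFW25}. Those papers match expansions at infinity
and use the Alt--Caffarelli--Friedman formula. Matching at a finite point
requires neither, and it treats all dimensions together. The three-ball
argument goes back to \cite{Sim85}, and the barrier in Lemma~\ref{lem:mp} to
\cite{ACS08,CSS08}. The explicit solutions are variants of the classical
formula for the potential of an ellipsoid. The compact case and the convexity
statement are not new for $\sigma=1/2$ \cite{EY24}; we include proofs for all
$\sigma$.

\medskip

{\bf 3. Organization of the paper.-}
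Section~\ref{sec:main} contains the statements. Section~\ref{sec:prelim}
proves the maximum principle, convexity, and a compactness result for
differences of solutions. We construct the explicit solutions in
Section~\ref{sec:explicit} and prove the classification in
Section~\ref{sec:proof}. The two corollaries are proved in
Section~\ref{sec:cor}.

\section{Main results}\label{sec:main}

We identify $\R^d$ with $\{z=0\}$ and write $x=(x',x_d)$. The ball of radius
$r$ about the origin in $\R^{d+1}$ is $B_r$, and $H^1_a$ is the Sobolev space
with weight $|z|^a$. Averages over balls and spheres are taken with this
weight. We set
\[
N:=d+1+a=d+2-2\sigma,\qquad \|w\|_r:=\Big(\fint_{B_r}w^2\Big)^{1/2}.
\]
A \emph{global solution} is a continuous function
$u\in H^1_{a,\mathrm{loc}}(\R^{d+1})$ that satisfies \eqref{eq:problem} in the
weak sense. It has \emph{quadratic growth} if $|u(X)|\le C(1+|X|)^2$. Global
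solutions are preserved by rigid motions of $\R^d$, by dilations, and by
multiplication by positive constants.

We first list the solutions.

\begin{theorem}[Explicit solutions]\label{thm:explicit}
Let $Q$ be a concave polynomial on $\R^d$ of degree at most two which is
positive somewhere. There is exactly one global solution $u$ with quadratic
growth such that
\begin{equation}\label{eq:density}
\rho_u=Q_+^{1-\sigma}\,dx\quad\text{on }\R^d.
\end{equation}
Its contact set is $\{Q\ge0\}$.
\end{theorem}

For instance, the solution whose contact set is the paraboloid
$\{\sum_{i<d}x_i^2/b_i\le2x_d\}$ is, on $\R^d$, a multiple of
\[
\int_0^\infty\Big(\sum_{i<d}\frac{x_i^2}{b_i+s}-2x_d-s\Big)_+
\frac{s^{\sigma-1}\,ds}{\prod_{i<d}\sqrt{b_i+s}}.
\]
Our main result is that the list is complete.

\begin{theorem}[Classification]\label{thm:main}
Let $d\ge1$ and $\sigma\in(0,1)$. A global solution with quadratic growth is
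either a polynomial or one of the solutions in Theorem~\ref{thm:explicit}. In
particular, its contact set is empty, an affine subspace, a half-space, an
ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{theorem}

The growth assumption can be weakened.

\begin{corollary}[Sharp growth condition]\label{cor:growth}
Theorem~\ref{thm:main} holds for global solutions with
$|u(X)|\le C(1+|X|)^\kappa$ for some $\kappa<2+2\sigma$. It fails for
$\kappa=2+2\sigma$.
\end{corollary}

Finally, we describe local solutions at all small scales near a point of
frequency at most two. For $x_0\in\R^d$, let
\[
I(x_0,r):=\fint_{\partial B_r(x_0)}u^2,\qquad
\cN(x_0,r):=\frac{r\int_{B_r(x_0)}|z|^a|\nabla u|^2}
{\int_{\partial B_r(x_0)}|z|^au^2}.
\]

\begin{corollary}[Blow-ups with moving centers]\label{cor:blowup}
Let $u\not\equiv0$ solve \eqref{eq:problem} in $B_1$, with $\cN(0,0^+)\le2$.
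Let $x_j\to0$ in $\R^d$ and $r_j\downarrow0$. Then a subsequence of
\[
u_j:=I(x_j,r_j)^{-1/2}\,u(x_j+r_j\,\cdot)
\]
converges locally uniformly to a nonzero polynomial or to a solution from
Theorem~\ref{thm:explicit}. In the second case, $\Lambda_{u_j}\to\{Q\ge0\}$
locally in the Hausdorff sense.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

All functions on $\R^{d+1}$ below are even in $z$. The words harmonic and
subsolution refer to $L_a$, and
$\Delta_a:=|z|^{-a}L_a=\Delta+az^{-1}\partial_z$. We use three standard facts.

\begin{enumerate}
\item[(P1)] The weight $|z|^a$ is in the Muckenhoupt class $A_2$, so the
comparison principle and Rellich's theorem hold. For $r<r'$ and $t>0$, a
nonnegative subsolution in $B_{r'}$ satisfies
\begin{equation}\label{eq:moser}
\sup_{B_r}w\le C\Big(\fint_{B_{r'}}w^t\Big)^{1/t},\qquad
r\,\|\nabla w\|_r\le C\|w\|_{r'},
\end{equation}
with $C=C(d,\sigma,t,r'/r)$. If $w\in H^1_{a,\mathrm{loc}}$ is continuous and
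is a subsolution in $\{w>0\}$, then $w_+$ is a subsolution. See
\cite{FKS82,HKM06}.

\item[(P2)] Even harmonic functions are smooth, also across $\{z=0\}$, and
satisfy the usual scale-invariant interior derivative estimates \cite{STV21}.
Entire ones with polynomial growth are polynomials, and an even harmonic
polynomial is determined by its restriction to $\R^d$ \cite{CSS08}.

\item[(P3)] The even homogeneous harmonic polynomials span a dense subspace of
the even functions in $L^2(\partial B_1,|z|^a)$. Indeed,
$P\mapsto\Delta_a((1-|X|^2)P)$ is injective, hence bijective, on even
polynomials of degree at most $k$. So every even polynomial agrees on
$\partial B_1$ with a harmonic one.
\end{enumerate}

The even homogeneous harmonic polynomials of degree $0$ and $1$ are spanned by
$1$ and by $x_1,\dots,x_d$. Those of degree $2$ are
\[
p_A(X):=x\cdot Ax-\frac{\tr A}{1+a}\,z^2,\qquad A\text{ symmetric}.
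\]
If $A\ge0$, then $p_A$ is a global solution.

\begin{lemma}[Maximum principle]\label{lem:mp}
Let $u,v$ be global solutions and $w:=u-v$.
\begin{enumerate}
\item[(i)] The functions $w_+$ and $w_-$ are subsolutions. They vanish on
$\Lambda_u$ and on $\Lambda_v$, respectively.
\item[(ii)] Let $\delta^2:=(1+a)/(2d)$ and $c_0>0$. If $w\ge c_0$ on
$\{|x|\le2,\ |z|=\delta\}$ and $w\ge-c_0$ on $\{|x|\le2,\ |z|\le\delta\}$, then
$w\ge0$ on $\{|x|\le1,\ |z|\le\delta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Lambda_u$ we have $w=-v\le0$. Outside $\Lambda_u$ we have
$L_aw=\rho_v\ge0$. Thus (P1) gives the claim for $w_+$, and the claim for $w_-$
is symmetric.

For (ii), fix $|x_0|\le1$ and consider
\[
f:=w+2c_0\Big(|x-x_0|^2-\frac{d}{1+a}z^2\Big)
\quad\text{in }D:=\{|x-x_0|<1,\ |z|<\delta\}.
\]
Then $f\ge0$ on $\partial D$ and on $\Lambda_v\cap D$, while $L_af\le0$ outside
$\Lambda_v$. Hence $f_-$ is a subsolution that vanishes on $\partial D$, and
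$f\ge0$ in $D$. At $x=x_0$ this gives $w(x_0,z)\ge0$.
\end{proof}

Recall that the recession cone of a nonempty closed convex set $E$ is the
closed convex cone $\{e:E+te\subset E\text{ for all }t\ge0\}$. It is trivial if
and only if $E$ is bounded.

\begin{lemma}[Convexity]\label{lem:convex}
Let $u$ be a global solution with quadratic growth.
\begin{enumerate}
\item[(i)] Along a sequence $R\to\infty$, the functions
$u_R:=R^{-2}u(R\,\cdot)$ converge in $L^2_{\mathrm{loc}}$ to $p_A$ for some
$A\ge0$.
\item[(ii)] The function $u(\cdot,z)$ is convex for every $z$. In particular,
$\Lambda_u$ is convex.
\item[(iii)] If $\Lambda_u\neq\varnothing$ and $e$ belongs to its recession
cone, then $u(\cdot+e)\le u$ in $\R^{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $K:=|X|^{-N-2}\big(|x|^2-\frac{d}{1+a}z^2\big)$ is harmonic
away from the origin and equals $|x|^{-N}$ on $\R^d$. Let $\eta_R\ge0$ be a
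standard radial cutoff, equal to one on $B_R\setminus B_2$ and supported in
$B_{2R}\setminus B_1$. Then
\[
\int\eta_RK\,d\rho_u=-\int u\,L_a(\eta_RK)\le C
\]
uniformly in $R$. Indeed, the integrand on the right is supported in
$B_2\cup(B_{2R}\setminus B_R)$, and the outer annulus contributes
$O(R^2R^{-N-2}R^N)$. Thus $\int_{|x|>2}|x|^{-N}d\rho_u<\infty$, and so
$\rho_u(B_R)=o(R^N)$. This says that $\rho_{u_R}\to0$ on bounded sets.

The functions $u_R$ are locally uniformly bounded. By Lemma~\ref{lem:mp}(i)
with $v=0$ and \eqref{eq:moser}, they are bounded in $H^1_{a,\mathrm{loc}}$. A
subsequence converges weakly in this space, strongly in $L^2_{\mathrm{loc}}$,
and in $C^2_{\mathrm{loc}}(\{z\ne0\})$. The limit is entire, harmonic and
bounded by $C|X|^2$, so it equals some $p_A$. Its trace on $\R^d$ is
nonnegative, so $A\ge0$.

(ii) Fix $y\in\R^d$ and let $w:=u(\cdot+y)+u(\cdot-y)-2u$. Then $w\ge0$ on
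$\Lambda_u$ and $L_aw\le0$ outside $\Lambda_u$. Hence $w_-$ is a subsolution.
For $X\in B_2$ with $z\neq0$,
\[
w(RX)=\int_{-1}^1(1-|\tau|)\;y\cdot D_x^2u_R(X+\tau y/R)\,y\;d\tau.
\]
Interior estimates bound this by $C|z|^{-2}$, uniformly for $R\ge1$. Along the
sequence in (i), it tends to $2y\cdot Ay\ge0$. Take $t:=(1+a)/4$, so that
$|z|^{a-2t}$ is locally integrable. By \eqref{eq:moser} and dominated
convergence,
\[
\sup_{B_R}w_-\le C\Big(\fint_{B_2}w_-(R\,\cdot)^t\Big)^{1/t}\longrightarrow0 .
\]
Thus $w\ge0$ for every $y$, and $u(\cdot,z)$ is convex.

(iii) Let $0\le\varphi\in C_c^\infty(\R^d)$ and
$U(z):=\int u(x,z)\varphi(x)\,dx$. By (ii),
\[
(|z|^aU')'=-|z|^a\int u\,\Delta\varphi\,dx
-\Big(\int\varphi\,d\rho_u\Big)\delta_0\le0
\]
in the sense of distributions on $\R$. So $|z|^aU'$ is odd and nonincreasing,
and $U(z)\le U(0)$. Therefore $u(x,z)\le u(x,0)$. For $x_0\in\Lambda_u$ and
$t\ge1$ we get $u(x_0+te,z)\le0$, and then by convexity
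\[
u\big((1-t^{-1})x+t^{-1}x_0+e,\,z\big)\le(1-t^{-1})\,u(x,z).
\]
Letting $t\to\infty$ concludes the proof.
\end{proof}

In the rest of this section, $\cC\subset\R^d$ is a closed convex cone,
different from $\{0\}$, which contains no line. Let $\mathcal V$ be the closure
in $H^1_a(\partial B_1)$ of the even functions that vanish near $\cC$. The
weighted Dirichlet form on $\mathcal V$ has eigenvalues
$0\le\mu_1\le\mu_2\le\dots$, with eigenfunctions $\phi_k$ that form an
orthogonal basis of the even functions in $L^2(\partial B_1,|z|^a)$. Let
$\kappa_k$ be the larger root of $\kappa(\kappa+N-2)=\mu_k$. We put
\[
\Phi_k(X):=|X|^{\kappa_k}\phi_k(X/|X|),\qquad\text{normalized by }\|\Phi_k\|_1=1 .
\]
These functions are harmonic outside $\cC$. We also set
\begin{equation}\label{eq:theta}
\theta:=\Big(\sigma-\frac{d-1}{2}\Big)_+,\qquad
\Theta_0:=(|X|-x_d)^\theta,\qquad
\Theta_1:=(x_d+\theta|X|)\,\Theta_0,
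\end{equation}
where $\Theta_0\equiv1$ if $\theta=0$.

\begin{lemma}[Harmonic functions outside a cone]\label{lem:cone}
The following statements hold.
\begin{enumerate}
\item[(i)] We have $\kappa_1\le\sigma$, $\kappa_2\ge1$ and $\kappa_{d+2}\ge2$.
After a change of sign, $\Phi_1>0$ in $\{z\ne0\}$.
\item[(ii)] If $\cC=\{te_d:t\ge0\}$, then $\Phi_1$ is a multiple of $\Theta_0$,
and $\kappa_{d+1}=1+\theta$. The functions $\Phi_1,\dots,\Phi_{d+1}$ span the
same space as $\Theta_0,\Theta_1,x_1,\dots,x_{d-1}$.
\item[(iii)] Let $W$ be locally bounded in $B_R$ and harmonic in
$B_R\setminus\cC$. Assume that on each smaller ball $W$ is an $H^1_a$ limit of
functions that vanish near $\cC$. Then $W=\sum_kc_k\Phi_k$ and
$\|W\|_r^2=\sum_kc_k^2r^{2\kappa_k}$ for $r\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P3), the eigenvalues without the constraint on $\cC$ correspond to degree
$0$ once, to degree $1$ with multiplicity $d$, and then to degrees at least
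$2$. The min-max principle gives $\kappa_2\ge1$ and $\kappa_{d+2}\ge2$.

We next prove (ii). Let $\varrho:=|(x',z)|$. Near $e_d$, the weighted measure
of the sphere scales like $\varrho^{d-2\sigma}d\varrho$. If $\theta=0$, then
$d-2\sigma\ge1$, and a logarithmic cutoff shows that $1,x_1,\dots,x_d$ belong
to $\mathcal V$.

If $\theta>0$, then $N=3-2\theta$. The function $\omega:=|X|-x_d$ satisfies
\[
|\nabla\omega|^2=\frac{2\omega}{|X|},\qquad
\Delta_a\omega=\frac{N-1}{|X|},\qquad
\nabla\omega\cdot\nabla(x_d+\theta|X|)=\frac{(\theta-1)\omega}{|X|}.
\]
These identities give $\Delta_a\Theta_0=\Delta_a\Theta_1=0$ outside $\cC$. Near
$e_d$ we have $\omega\asymp\varrho^2$, so the energies of $\Theta_0$ and
$\Theta_1$ there are bounded by $C\int_0^1\varrho^{2\theta-1}d\varrho<\infty$.
The functions $\Theta_0,\Theta_1,x_1,\dots,x_{d-1}$ are continuous and vanish
at $e_d$. By truncation, they belong to $\mathcal V$.

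In both cases we have found $d+1$ independent eigenfunctions, of degrees
$\theta$, $1$ and $1+\theta$. Since $\kappa_{d+2}\ge2$, they are the first
$d+1$. This proves (ii).

A general $\cC$ lies in $\{x_d\ge0\}$ after a rotation. By the computation
above for $d=1$, the function $((x_d^2+z^2)^{1/2}-x_d)^\sigma$ is harmonic
outside this half-space, vanishes on it, and has locally finite energy. It
belongs to $\mathcal V$ and has Rayleigh quotient $\sigma(\sigma+N-2)$. Hence
$\kappa_1\le\sigma$. Since $\mu_1$ is simple and $|\phi_1|$ is also a
minimizer, we may take $\phi_1\ge0$. The strong maximum principle completes
(i).

For (iii), note that $W(r\,\cdot)\in\mathcal V$ for almost every $r$. Testing
the equation with $\eta(|X|)\phi_k(X/|X|)$ shows that the $k$-th coefficient of
$W(r\,\cdot)$ is a combination of $r^{\kappa_k}$ and $r^{2-N-\kappa_k}$. The
second exponent is negative: for $d\ge2$ because $N>2$, and for $d=1$ because
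$\kappa_1=\sigma$ by (ii). Since $W$ is locally bounded, the second term is
absent. The formula for the norm follows from orthogonality.
\end{proof}

We say that a set $E\subset\R^d$ is \emph{$\varepsilon$-close} to $\cC$ if, for
some $\xi\in\R^d$ with $|\xi|\le\varepsilon$,
\[
\xi+\cC\subset E\subset\{x:\dist(x,\cC)\le\varepsilon(1+|x|)\}.
\]
If $E$ is closed and convex with recession cone $\cC$, then
$\dist(x,\cC)=o(|x|)$ as $x\to\infty$ in $E$. Hence $E/R$ is
$\varepsilon$-close to $\cC$ for all large $R$.

Let $\cD_\varepsilon$ be the class of differences $u-v$ of global solutions
whose contact sets are both $\varepsilon$-close to $\cC$. It is preserved by
positive multiples and by $w\mapsto w(r\,\cdot)$ for $r\ge1$. The next result
replaces decay at infinity. Its growth assumption is not required to be uniform
in $j$.

\begin{proposition}[Compactness of differences]\label{prop:compact}
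Let $\kappa>0$ be different from every $\kappa_k$. Let
$w_j\in\cD_{\varepsilon_j}$ with $\varepsilon_j\to0$. Assume that, for each
$j$, $w_j\not\equiv0$ and $w_j(X)=o(|X|^\kappa)$ as $|X|\to\infty$. Then
$\|w_j\|_1>0$ for large $j$, and a subsequence of $w_j/\|w_j\|_1$ converges, in
$L^2_{\mathrm{loc}}(\R^{d+1})$ and in
$C^1_{\mathrm{loc}}(\R^{d+1}\setminus\cC)$, to a function
\[
W=\sum_{\kappa_k<\kappa}c_k\Phi_k,\qquad\|W\|_1=1 .
\]
\end{proposition}

\begin{proof}
\step{1}{Limits}
Let $f_j\in\cD_{\varepsilon_j}$, with $\varepsilon_j\to0$, be bounded in
$L^2(B_R,|z|^a)$. By Lemma~\ref{lem:mp}(i) and \eqref{eq:moser}, the sequence
is bounded in $L^\infty\cap H^1_a$ on smaller balls. On these balls a
subsequence converges weakly in $H^1_a$ and strongly in $L^2$ to some $W$. Each
compact subset of $B_R\setminus\cC$ eventually avoids both contact sets. So $W$
is harmonic in $B_R\setminus\cC$, and the convergence there is locally $C^1$ by
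(P2).

There are $\xi_j^\pm\in\R^d$, tending to zero, such that the continuous
functions $(f_j)_\pm(\cdot+\xi_j^\pm)$ vanish on $\cC$. By truncation, they
belong to the $H^1_a$ closure of the functions that vanish near $\cC$. This
subspace is weakly closed, so it contains $W_\pm$. Hence
Lemma~\ref{lem:cone}(iii) applies to $W$.

\step{2}{Three-ball inequality}
We claim that there is $\varepsilon_0>0$ such that every
$f\in\cD_{\varepsilon_0}$ satisfies
\begin{equation}\label{eq:three}
\|f\|_2>2^\kappa\|f\|_1\quad\Longrightarrow\quad\|f\|_4>2^\kappa\|f\|_2 .
\end{equation}
Otherwise, there are $f_j\in\cD_{1/j}$ with $\|f_j\|_2=1$,
$\|f_j\|_1\le2^{-\kappa}$ and $\|f_j\|_4\le2^\kappa$. By Step~1, a limit
$W=\sum c_k\Phi_k$ satisfies the same three relations. Put
$t_k:=c_k^24^{\kappa_k}$. Then $\sum t_k=1$ and
\[
\sum_kt_k\big(4^{\kappa-\kappa_k}+4^{\kappa_k-\kappa}\big)
=4^\kappa\|W\|_1^2+4^{-\kappa}\|W\|_4^2\le2 .
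\]
This is impossible, since each bracket is larger than $2$.

\step{3}{Conclusion}
Let $\varepsilon_j\le\varepsilon_0$. If $\|w_j\|_{2r}>2^\kappa\|w_j\|_r$ for
some $r\ge1$, then iterating \eqref{eq:three} gives
$\|w_j\|_{2^ir}\ge c\,2^{i\kappa}$ for all $i\ge1$, with $c>0$. This
contradicts the growth assumption. Therefore
\[
\|w_j\|_{2^i}\le2^{i\kappa}\|w_j\|_1\qquad\text{for all }i\ge0 .
\]
In particular $\|w_j\|_1>0$. Step~1 and a diagonal argument give a limit
$W=\sum c_k\Phi_k$ of $w_j/\|w_j\|_1$, with $\|W\|_1=1$ and
$\|W\|_{2^i}\le2^{i\kappa}$. The last bound forces $c_k=0$ whenever
$\kappa_k>\kappa$.
\end{proof}

\section{Proof of Theorem \ref{thm:explicit}}\label{sec:explicit}

We treat ellipsoids and paraboloids together. For $s\ge0$, set
\[
\text{(E)}\quad n:=d,\ \ \ell_s(x):=1,\qquad\text{or}\qquad
\text{(P)}\quad n:=d-1,\ \ \ell_s(x):=2x_d+s .
\]
Given $b_1,\dots,b_n>0$, define for $s>0$
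\[
q_s(X):=\sum_{i\le n}\frac{x_i^2}{b_i+s}+\frac{z^2}{s},\qquad
m(s):=s^{\sigma-1}\prod_{i\le n}(b_i+s)^{-1/2}.
\]
Let $A$ be the diagonal matrix with entries
\begin{equation}\label{eq:Ai}
A_i:=\int_0^\infty\frac{m(s)}{b_i+s}\,ds\qquad(i\le n),
\end{equation}
completed by $A_d:=0$ in case (P). Put
\[
Q_0(x):=\ell_0(x)-\sum_{i\le n}\frac{x_i^2}{b_i},\qquad
E:=\{Q_0\ge0\}\subset\R^d .
\]
For $X\notin E$, the function $\Psi(s,X):=q_s(X)-\ell_s(x)$ has
$\partial_s\Psi<0$ and changes sign on $(0,\infty)$. Let $\lambda(X)$ be its
zero, and let $\lambda:=0$ on $E$. Then $\lambda$ is continuous, and smooth
outside $E$. We define
\begin{equation}\label{eq:model}
v(X):=p_A(X)-\int_{\lambda(X)}^\infty q_s(X)\,m(s)\,ds
-\int_0^{\lambda(X)}\ell_s(x)\,m(s)\,ds .
\end{equation}

\begin{lemma}[Ellipsoid and paraboloid solutions]\label{lem:model}
The function $v$ is a global solution with $\Lambda_v=E$, and $\rho_v$ is a
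positive multiple of $(Q_0)_+^{1-\sigma}dx$. Moreover,
\begin{equation}\label{eq:modelgrowth}
|v(X)-p_A(X)|\le C(1+|X|)^{1+\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
On $\R^d$, \eqref{eq:Ai} gives $v=\int_0^\infty\Psi_+\,m\,ds$. This vanishes on
$E$ and is positive elsewhere.

Outside $E$, the relation $\Psi(\lambda,X)=0$ cancels the terms containing
$\nabla\lambda$, and so
\[
\nabla v=\nabla p_A-\int_\lambda^\infty\nabla q_s\,m\,ds
-\int_0^\lambda\nabla\ell_s\,m\,ds .
\]
Direct computation gives $\Delta_aq_s=-4m'(s)/m(s)$ and
$|\nabla_X\Psi|^2=-4\partial_s\Psi$. The second identity implies
$\nabla_X\Psi\cdot\nabla\lambda=4$ at $s=\lambda$. Therefore
\[
\Delta_av=4\int_\lambda^\infty m'\,ds
+m(\lambda)\,\nabla_X\Psi\cdot\nabla\lambda=0\qquad\text{outside }E .
\]

The quotient $z^2/\lambda=\ell_\lambda-\sum_{i\le n}x_i^2/(b_i+\lambda)$ extends
continuously to $\R^{d+1}$ and equals $(Q_0)_+$ on $\R^d$. The function
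$F(\lambda):=\lambda^{1-\sigma}\int_\lambda^\infty s^{-1}m\,ds$ is continuous on
$[0,\infty)$, with $F(0)>0$. Hence
$z^2\int_\lambda^\infty s^{-1}m\,ds=(z^2/\lambda)\lambda^\sigma F(\lambda)$ is
continuous, and so is $v$. For $z>0$,
\[
z^a\partial_zv=-\frac{2\tr A}{1+a}\,z^{1+a}
-2\Big(\frac{z^2}{\lambda}\Big)^{1-\sigma}F(\lambda).
\]
Thus $\nabla_xv$ and $|z|^a\partial_zv$ are locally bounded. It follows that
$v\in H^1_{a,\mathrm{loc}}$ and $\rho_v=4F(0)(Q_0)_+^{1-\sigma}dx$.

Finally, let $b:=1+\sum b_i$. For $s>\lambda$ we have
$q_s\le\frac{b+\lambda}{b+s}\,\ell_\lambda$. Since $m\le Cs^{\sigma-1}$, both
integrals in \eqref{eq:model} are bounded by
$C(1+\lambda)^\sigma\max_{s\le\lambda}|\ell_s|$. We have $\lambda\le|X|^2$ in
case (E) and $\lambda\le2|X|$ in case (P). This gives \eqref{eq:modelgrowth}.
\end{proof}

\begin{lemma}[Prescribing the quadratic part]\label{lem:onto}
Given $A_1,\dots,A_n>0$, there are $b_1,\dots,b_n>0$ such that \eqref{eq:Ai}
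holds.
\end{lemma}

\begin{proof}
We may assume $n\ge1$. On $[0,\infty)^n$, consider the lower semicontinuous
function
\[
J(b):=\sum_iA_ib_i+2\int_0^\infty s^{\sigma-1}
\Big[\prod_i(b_i+s)^{-1/2}-(1+s)^{-n/2}\Big]ds\in(-\infty,+\infty].
\]
The integral does not increase if every $b_i$ is replaced by $t:=\max_ib_i$.
The resulting function of $t$ has derivative $-c\,t^{\sigma-1-n/2}$, so it is
$o(t)$ at infinity. Hence $J$ is coercive and has a minimizer. We have
\[
\partial_iJ=A_i-\int_0^\infty\frac{m(s)}{b_i+s}\,ds ,
\]
and this tends to $-\infty$ as $b_i\downarrow0$ with the other variables fixed.
So the minimizer lies in $(0,\infty)^n$, where $\nabla J=0$ is \eqref{eq:Ai}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:explicit}}]
If $Q$ is constant, a multiple of $-|z|^{2\sigma}$ satisfies
\eqref{eq:density}. Otherwise, after a rigid motion, $Q$ is a positive multiple
of a polynomial $Q_0$ of type (E) or (P) in the first $d'\le d$ variables. We
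take a multiple of the corresponding function \eqref{eq:model}, extended as a
constant in the other variables.

Two solutions with quadratic growth that satisfy \eqref{eq:density} differ by
an even harmonic polynomial. It vanishes on the open subset $\{Q>0\}$ of
$\R^d$, so it is zero by (P2).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has six steps. Step~1 deals with bounded contact sets. Steps~2 and~3
show that, in the unbounded case, $u$ approaches a quadratic polynomial at a
power rate. Step~4 shows that this polynomial degenerates in exactly one
direction. In Step~5 we choose the reference paraboloid, and in Step~6 we prove
that it gives the solution $u$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Write $\Lambda:=\Lambda_u$ and $\rho:=\rho_u$. If $\rho=0$, then $u$ is a
polynomial by (P2). Its restriction to $\R^d$ is nonnegative and of degree at
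most two, so $\Lambda$ is empty or an affine subspace. We therefore assume
$\rho\ne0$. Then $\Lambda$ is nonempty, closed and convex. Let $\cC$ be its
recession cone.

If $\cC$ contains a line, then $u$ is constant in that direction by
Lemma~\ref{lem:convex}(iii). For $d=1$, this gives $u=-c|z|^{2\sigma}$. For
$d\ge2$, $u$ is a global solution in dimension $d-1$, and we conclude by
induction. From now on, $\cC$ contains no line.

\step{1}{Bounded contact sets}
Suppose that $\Lambda$ is bounded, and expand $u$ outside a large ball in the
basis given by (P3). The component of degree $k\ge1$ is a combination of $r^k$
and $r^{2-N-k}$, where $r=|X|$, and the second power decays. The component of
degree zero is a combination of $1$ and $\Gamma(r):=\int_r^1t^{1-N}dt$. The
coefficient of $\Gamma$ is determined by the total flux. By quadratic growth
and (P2),
\begin{equation}\label{eq:exterior}
u(X)=p_A(X)+\zeta\cdot x+c+c_{d,\sigma}\,\rho(\R^d)\,\Gamma(|X|)+o(1)
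\qquad\text{as }|X|\to\infty,
\end{equation}
with $c_{d,\sigma}>0$. Since $u\ge0$ on $\R^d$, we have $A\ge0$.

If $Ae=0$ for some $e\ne0$, then $0\le u(te,0)\le t\,\zeta\cdot e+C$ for all
large $|t|$. So $u$ is bounded on the line $\R e$. By convexity, $u(\cdot,0)$ is
constant in the direction $e$, which is impossible. Hence $A>0$, and we may
assume that $A$ is diagonal.

Lemmas~\ref{lem:model} and~\ref{lem:onto} give an ellipsoid solution with
quadratic part $p_A$. The dilation $v\mapsto\beta^2v(\cdot/\beta)$ preserves
$p_A$ and multiplies the mass by $\beta^N$. We choose $\beta$ so that the mass
equals $\rho(\R^d)$. Since $A$ is invertible, a translation then matches the
linear term in \eqref{eq:exterior}. For the resulting solution $v$, the
difference $w:=u-v$ has a finite limit at infinity.

Suppose that this limit is nonnegative; the other case is symmetric. The
subsolution $w_-$ tends to zero at infinity, so it vanishes. Then $w=w_+$ is a
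subsolution, which means $\rho_v\ge\rho$. The masses are equal, so $w$ is
harmonic and bounded, hence constant. Since $w\ge0$ everywhere and $w\le0$ on
$\Lambda$, we conclude that $u=v$.

In the remaining steps $\Lambda$ is unbounded, so $\cC\neq\{0\}$ and the
results of Section~\ref{sec:prelim} apply to $\cC$. We fix
$\gamma\in(\sigma,1)$.

\step{2}{Growth along a recession direction}
Let $e\in\cC$ be a unit vector and $h:=u-u(\cdot+e)$. By
Lemma~\ref{lem:convex}(iii), $h\ge0$. Also $h\not\equiv0$, since
$-e\notin\cC$. We claim that
\begin{equation}\label{eq:hlimit}
\frac{h(R\,\cdot)}{\|h\|_R}\longrightarrow\Phi_1\qquad\text{as }R\to\infty,
\end{equation}
in $L^2_{\mathrm{loc}}(\R^{d+1})$ and locally uniformly outside $\cC$.

Indeed, for any $R_j\to\infty$, Proposition~\ref{prop:compact} applies to
$h(R_j\,\cdot)$ with an admissible $\kappa>2$. Any limit $W$ is a nonnegative
finite combination of the $\Phi_k$. Its part of highest degree is nonnegative
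and nonzero, so it is not orthogonal to $\Phi_1$. Thus the highest degree is
$\kappa_1$, and $W=\Phi_1$.

It follows that $\|h\|_{2R}/\|h\|_R\to2^{\kappa_1}<2^\gamma$. Since $h$ is a
subsolution, \eqref{eq:moser} gives
\begin{equation}\label{eq:hgrowth}
0\le h(X)\le C(1+|X|)^\gamma .
\end{equation}

Testing with a cutoff, we see that the nonnegative measure $\nu:=L_ah$
satisfies $\nu(B_R)\le CR^{N-2+\gamma}$ for $R\ge1$. On the other hand,
$\nu(S)=\rho(S+e)-\rho(S)$ for bounded Borel sets $S$. As $M\to\infty$, we have
$\dist(-Me,\Lambda)/M\to\dist(-e,\cC)>0$. So for each $R\ge1$ there is an
integer $M\le CR$ such that $B_R-Me$ does not meet $\Lambda$. A telescoping sum
yields
\begin{equation}\label{eq:mass}
\rho(B_R)=\sum_{k=1}^M\nu(B_R-ke)\le CR^{N-1+\gamma}.
\end{equation}

\step{3}{The quadratic part}
We show that there is $A\ge0$ such that
\begin{equation}\label{eq:rate}
|u(X)-p_A(X)|\le C(1+|X|)^{1+\gamma}.
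\end{equation}
For dyadic $R\ge1$, let $H_R$ be the harmonic function in $B_R$ with boundary
values $u$. Then $u\ge H_R$. Testing with $R^2-|X|^2$ gives
\[
2N\int_{B_R}|z|^a(u-H_R)=\int_{B_R}(R^2-|x|^2)\,d\rho .
\]
By \eqref{eq:mass},
\begin{equation}\label{eq:replacement}
\fint_{B_R}|u-H_R|\le CR^{1+\gamma}.
\end{equation}
Hence (P2) implies
\[
|D^k(H_R-H_{2R})|\le CR^{1+\gamma-k}\quad\text{in }B_{R/2},\qquad 0\le k\le3 .
\]
Quadratic growth also gives $|D^3H_R|\le C/R$ in $B_{R/2}$.

We sum the estimate for $H_R-H_{2R}$ over the scales above $R$ when $k=2,3$,
and over the scales below $R$ when $k=0,1$. This shows that the quadratic
Taylor term of $H_R$ at the origin converges to some $p_A$, with an error
$O(R^{\gamma-1})$ in the coefficients, and that
\[
\sup_{B_{R/2}}|D^3H_R|\le CR^{\gamma-2},\qquad
|\nabla H_R(0)|\le CR^\gamma,\qquad |H_R(0)|\le CR^{1+\gamma}.
\]
So $|H_R-p_A|\le CR^{1+\gamma}$ in $B_{R/2}$. Together with
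\eqref{eq:replacement}, this gives
$\fint_{B_{R/2}}|u-p_A|\le CR^{1+\gamma}$. By Lemma~\ref{lem:convex}(i),
$A\ge0$. Thus $p_A$ is a global solution and $|u-p_A|$ is a subsolution. Now
\eqref{eq:rate} follows from \eqref{eq:moser}.

\step{4}{The recession cone is a ray}
The function $u$ vanishes on a translate of $\cC$, so \eqref{eq:rate} gives
$\cC\subset\ker A$. Conversely, let $e\in\ker A$ be a unit vector and
$w:=u(\cdot+e)-u$. For $R\ge2$ and $X\in B_R$, the convex function
$t\mapsto u(X+te)-p_A(X)$ is $O(R^{1+\gamma})$ on $[-R,R]$, by
\eqref{eq:rate}. Hence $|w|\le CR^\gamma$ in $B_R$.

We claim that $w$ does not change sign. We may assume $w\not\equiv0$. Apply
Proposition~\ref{prop:compact} with $\kappa\in(\gamma,1)$, so that
$\kappa_1<\kappa<\kappa_2$. Along some sequence $R_j\to\infty$, the functions
$w_j:=w(R_j\,\cdot)/\|w\|_{R_j}$ converge to $\Phi_1$ or to $-\Phi_1$. Suppose
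that the limit is $\Phi_1$; the other case is symmetric. Then $w_j\ge c_0>0$ on
$\{|x|\le2,\ |z|=\delta\}$ for large $j$. Moreover, the subsolutions $(w_j)_-$
tend to zero in $L^2_{\mathrm{loc}}$, hence locally uniformly. By
Lemma~\ref{lem:mp}(ii), $w\ge0$ on $\{|x|\le R_j,\ |z|\le\delta R_j\}$. Letting
$j\to\infty$ proves the claim.

If $w\le0$, then $\Lambda+e\subset\Lambda$, and so $e\in\cC$. If $w\ge0$, then
likewise $-e\in\cC$. Thus the unit sphere of $\ker A$ is covered by the closed
sets $\cC$ and $-\cC$. They both meet this sphere and are disjoint on it. So
the sphere is disconnected, and $\dim\ker A=1$.

After a rotation, $\cC=\{te_d:t\ge0\}$ and
$A=\operatorname{diag}(A_1,\dots,A_{d-1},0)$ with $A_i>0$. The sets
$\Lambda\cap\{x_d\le t\}$ have trivial recession cone, so they are compact.
After a translation, $0\in\Lambda\subset\{x_d\ge0\}$. Estimate \eqref{eq:rate}
remains valid, and from now on we take $e=e_d$ in Step~2.

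\step{5}{Choice of the reference paraboloid}
For $R\ge0$, let
\[
g(R):=\min_{x'\in\R^{d-1}}u(x',-R,0),
\]
and let $y_R=(y_R',-R)\in\R^d$ be a point where the minimum is attained. By
\eqref{eq:rate}, such a point exists, and
$|y'_R|\le CR^{(1+\gamma)/2}=o(R)$ as $R\to\infty$. The function $g$ is convex,
$g(0)=0$, and $g(R)>0$ for $R>0$.

For $R>0$, the function $u$ is smooth near $y_R$, and $u(y'_R,-\,\cdot\,,0)$
touches $g$ from above at $R$. So $g$ is differentiable, and
\[
\nabla_{x'}u(y_R)=0,\qquad -\partial_du(y_R)=g'(R)>0 .
\]
By convexity, $h(y_R)\le g'(R)\le h(y_R-e_d)$. In particular,
$g'(R)\le CR^\gamma$ for $R\ge1$, by \eqref{eq:hgrowth}. For fixed $\tau>0$ we
have $y_{\tau R}/R\to-\tau e_d$. Thus \eqref{eq:hlimit} and
Lemma~\ref{lem:cone}(ii) give $g'(\tau R)/g'(R)\to\tau^\theta$. Since $g'$ is
nondecreasing, dominated convergence yields
\begin{equation}\label{eq:g}
\frac{g(R)}{R\,g'(R)}=\int_0^1\frac{g'(\tau R)}{g'(R)}\,d\tau
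\longrightarrow\frac1{1+\theta},
\qquad\text{and hence}\qquad\frac{g(R)}{g'(R)^2}\longrightarrow\infty .
\end{equation}

Let $v$ be a solution \eqref{eq:model} of type (P) with the same matrix $A$. It
exists by Lemma~\ref{lem:onto}. On the negative $x_d$-axis we have
$\nabla_{x'}v=0$ and
\[
G(t):=v(-te_d)=\int_0^{2t}(2t-s)\,m(s)\,ds,\qquad
G'(t)=2\int_0^{2t}m(s)\,ds .
\]
As $t\to0$, the ratio $G/(G')^2$ is of order $t^{1-\sigma}$. As $t\to\infty$,
the function $G'$ is asymptotic to a positive multiple of $t^\theta$, $\log t$
or $1$, according as $2\sigma$ is larger than, equal to or smaller than $d-1$.
In all three cases,
\begin{equation}\label{eq:G}
\frac{G(t)}{t\,G'(t)}\longrightarrow\frac1{1+\theta},\qquad
\frac{G(t)}{G'(t)^2}\longrightarrow\infty .
\end{equation}
By continuity, for each $R>0$ there is $t_R>0$ with
\[
\frac{G(t_R)}{G'(t_R)^2}=\frac{g(R)}{g'(R)^2}.
\]
By \eqref{eq:g}, $t_R\to\infty$ as $R\to\infty$. Define
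\[
\beta_R:=\frac{g'(R)}{G'(t_R)},\qquad \xi_R:=y_R+\beta_Rt_Re_d,\qquad
v^R(X):=\beta_R^2\,v\Big(\frac{X-\xi_R}{\beta_R}\Big).
\]
Then $v^R$ is a paraboloid solution, and by construction
\begin{equation}\label{eq:touch}
v^R(y_R)=u(y_R),\qquad\nabla_xv^R(y_R)=\nabla_xu(y_R).
\end{equation}
Moreover, \eqref{eq:g} and \eqref{eq:G} give
\[
\frac{\beta_Rt_R}{R}=\frac{g(R)}{R\,g'(R)}\cdot\frac{t_RG'(t_R)}{G(t_R)}
\longrightarrow1 .
\]
Therefore $\beta_R=o(R)$ and $|\xi_R|=o(R)$. It follows that
\[
\frac1R\,\Lambda_{v^R}=\frac{\xi_R}{R}
+\Big\{\sum_{i<d}\frac{x_i^2}{b_i}\le\frac{2\beta_R}{R}\,x_d\Big\}
\]
is $\varepsilon$-close to $\cC$, with $\varepsilon\to0$ as $R\to\infty$. The
same holds for $\Lambda/R$.

\step{6}{$u=v^R$ for large $R$}
Suppose that $u\not\equiv v^{R_j}$ for a sequence $R_j\to\infty$, and set
\[
w_j:=(u-v^{R_j})(R_j\,\cdot).
\]
By Step~5, $w_j\in\cD_{\varepsilon_j}$ with $\varepsilon_j\to0$. By
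\eqref{eq:modelgrowth} and \eqref{eq:rate}, each $w_j$ is $O(|X|^{1+\gamma})$
at infinity. Fix $\kappa\in(1+\gamma,2)$, so that
$\kappa_{d+1}<\kappa<\kappa_{d+2}$. By Proposition~\ref{prop:compact} and
Lemma~\ref{lem:cone}(ii), a subsequence of $w_j/\|w_j\|_1$ converges, in $C^1$
near $-e_d$, to a nonzero function
\[
W=c\,\Theta_0+c'\,\Theta_1+\sum_{i<d}c_ix_i .
\]
Since $y_{R_j}/R_j\to-e_d$, \eqref{eq:touch} implies
\[
W(-e_d)=0,\qquad\nabla_xW(-e_d)=0 .
\]
The functions $\Theta_0$ and $\Theta_1$ are even in $x'$, so $c_i=0$ for all
$i<d$. By \eqref{eq:theta},
\[
W(-te_d)=(2t)^\theta\big(c-(1-\theta)c't\big),\qquad t>0 .
\]
This function has a double zero at $t=1$ only if $c=c'=0$. So $W=0$, a
contradiction.

Thus $u=v^R$ for all large $R$. By Lemma~\ref{lem:model}, $u$ is one of the
solutions in Theorem~\ref{thm:explicit}.
\end{proof}

\section{Proof of Corollaries \ref{cor:growth} and \ref{cor:blowup}}\label{sec:cor}

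We use the following results from \cite{CS07,CSS08}; see also \cite{ACS08} for
$\sigma=1/2$. For a nonzero solution, the frequency $\cN(x_0,r)$ is
nondecreasing in $r$. It is constant only if $u$ is homogeneous about $x_0$,
and
\begin{equation}\label{eq:almgren}
\frac{d}{dr}\log I(x_0,r)=\frac{2\,\cN(x_0,r)}{r}.
\end{equation}
Locally bounded families of solutions are locally equicontinuous, and their
locally uniform limits are solutions. We also note that, by \eqref{eq:moser}, a
global solution with $I(0,R)\le CR^4$ for $R\ge1$ has quadratic growth.

\begin{proof}[\textbf{Proof of Corollary \ref{cor:growth}}]
Let $u\not\equiv0$. By \eqref{eq:almgren}, the limit
$\nu:=\lim_{R\to\infty}\cN(0,R)$ satisfies $\nu\le\kappa$. If $\nu\le2$, then
$u$ has quadratic growth and Theorem~\ref{thm:main} applies.

It remains to exclude $\nu\in(2,2+2\sigma)$. This frequency gap is known for
$\sigma=1/2$ \cite{FS24}, and we adapt the idea of that proof. A limit of
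$u(R\,\cdot)/I(0,R)^{1/2}$ is a nonzero $\nu$-homogeneous global solution $U$.
Its average $\bar U$ over the orthogonal group of $\R^d$ is harmonic in
$\{z>0\}$. Separating variables, and using regularity on the $z$-axis, we find
\[
\bar U=c\,|X|^\nu\,{}_2F_1\Big(-\frac\nu2,\frac{\nu+N-2}{2};\frac d2;1-t\Big),
\qquad t:=\frac{z^2}{|X|^2}.
\]
By Gauss's connection formula, as $t\to0$ the hypergeometric factor equals
$(\alpha_0+O(t))+t^\sigma(\alpha_1+O(t))$, where
\[
\alpha_0=\frac{\Gamma(d/2)\,\Gamma(\sigma)}
{\Gamma(\frac{d+\nu}{2})\,\Gamma(\sigma-\frac\nu2)},\qquad
\alpha_1=\frac{\Gamma(d/2)\,\Gamma(-\sigma)}
{\Gamma(-\frac\nu2)\,\Gamma(\frac{\nu+N-2}{2})}.
\]
Here $\Gamma$ is Euler's function. For $2<\nu<2+2\sigma$, both coefficients are
negative. But $\bar U\ge0$ on $\R^d$ requires $c\alpha_0\ge0$, while
$L_a\bar U\le0$ requires $c\alpha_1\le0$. Hence $c=0$. Then $U=0$ on $\R^d$ and
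$\rho_U=0$, so $U\equiv0$ by (P2). This is a contradiction.

Finally, $u=-|z|^{2\sigma}\big(x_1^2-\frac{z^2}{2+2\sigma}\big)$ is a global
solution, homogeneous of degree $2+2\sigma$. Its Riesz measure
$4\sigma x_1^2\,dx$ is nonzero and is not of the form \eqref{eq:density}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:blowup}}]
Given $\varepsilon>0$, choose $r_0$ with $\cN(0,r_0)<2+\varepsilon$. For large
$j$, continuity and monotonicity give $\cN(x_j,r)\le2+\varepsilon$ for all
$r\le r_0$. By \eqref{eq:almgren},
\[
\fint_{\partial B_R}u_j^2\le R^{4+2\varepsilon}
\qquad\text{for }1\le R\le r_0/r_j .
\]
So a subsequence converges locally uniformly to a global solution $U$. It
satisfies $\fint_{\partial B_1}U^2=1$ and $\fint_{\partial B_R}U^2\le R^4$ for
$R\ge1$. Theorem~\ref{thm:main} applies to $U$.

Suppose that $U$ is not a polynomial. A compact subset of $\{Q<0\}$ eventually
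avoids $\Lambda_{u_j}$, because $U>0$ on it. Every neighborhood of a point of
$\{Q\ge0\}$ eventually meets $\Lambda_{u_j}$, because $\rho_{u_j}$ converges
weakly to $Q_+^{1-\sigma}dx$. This proves the convergence of the contact sets.
\end{proof}

\section*{Statement on generative AI}
This paper, including its proofs, was written by an AI system.

\end{document}
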